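\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator*{\avg}{\mathbb{E}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diam}{diam}
\newcommand{\dd}{\,\mathrm{d}}

\title{Recurrence and the Ramsey Property\\ of Volume-Preserving Affine Groups}
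\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that whenever the plane is finitely coloured, one colour class contains the vertices of a parallelogram of every area. This answers a question of Erd\H{o}s and Graham. The same holds, in every dimension $d\geq 2$, for the affine images of any finite set with algebraic coordinates, and there are density and symplectic versions. In contrast, the statement fails for almost every planar set of seven points. The positive results come from a multiple recurrence theorem along $\SL_d(K)$, for $K$ a number field. To prove it, we run on Host--Kra factors an induction resembling the one along the centre by which Bader and Vigdorovich established stiffness on character spaces of nilpotent groups.
\end{abstract}

\section{Introduction}

This paper deals with finite colourings of $\R^d$, and with the way in which affine maps of a prescribed determinant move a finite set through such a colouring. No regularity is required of the colour classes.

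\begin{defn}
Let $G$ be a group of linear automorphisms of a vector space $V$ and let $F\subset V$ be finite. A \emph{$G$-copy} of $F$ is a set $t+gF$ with $t\in V$ and $g\in G$. We call $F$ \emph{$G$-Ramsey} if every finite colouring of $V$ admits a monochromatic $G$-copy of $F$.
\end{defn}

Gallai's theorem provides a monochromatic homothetic image of any finite set, but its size depends on the colouring. Graham \cite{Gra80} showed that for triangles the size can be prescribed: in any finite colouring of the plane, some colour class contains the vertices of a right triangle of every area. Erd\H{o}s and Graham \cite{EG79} asked whether this remains true for rectangles, or at least for parallelograms. Kova\v{c} \cite{Kov23} gave a negative answer for rectangles and left the case of parallelograms open. The parallelograms of area one are exactly the $\SL_2(\R)$-copies of $\{0,1\}^2$.

We answer the question for all algebraic configurations at once. Throughout, $d\geq 2$, and $\bG$ stands either for $\SL_d$ or, when $d$ is even, for the standard symplectic group $\Sp_d<\SL_d$.

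\begin{Thm}\label{thm:colour}
Every finite colouring of $\R^d$ has a colour class $E$ with the following property. For every number field $K\subset\R$, every finite set $F\subset K^d$ and every $M\in\GL_d(\R)$, there exist $t\in\R^d$ and $g\in\bG(K)$ such that
\[ t+MgF\subset E. \]
In particular, every finite subset of $\R^d$ with algebraic coordinates is $\bG(\R)$-Ramsey.
\end{Thm}

Take $\bG=\SL_d$ and let the determinant of $M$ vary. Since a regular polygon has a model with algebraic vertices, we obtain:

\begin{Cor}\label{cor:parallelogram}
In every finite colouring of the plane, some colour class contains the vertices of a parallelogram of every area, and of an affinely regular $n$-gon of every area for each $n\geq 3$. In every finite colouring of $\R^d$, some colour class contains the vertices of a parallelotope of every volume.
\end{Cor}

The arithmetic hypothesis in Theorem~\ref{thm:colour} cannot be removed.

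\begin{Thm}\label{thm:generic}
Let $F\subset\R^2$ consist of seven points whose fourteen coordinates are algebraically independent over $\Q$. Then some finite colouring of $\R^2$ admits no monochromatic set $t+gF$ with $\det g=\pm1$. In particular, almost every planar set of seven points fails to be $\SL_2(\R)$-Ramsey.
\end{Thm}

Theorem~\ref{thm:colour} is a consequence of a finitary density statement. Its second part extends Graham's lattice theorem \cite{Gra80} from simplices to arbitrary configurations, and from colourings to dense sets.

\begin{Thm}\label{thm:density}
Let $K$ be a number field, $F\subset K^d$ a finite set and $\delta>0$.
\begin{enumerate}
\item There is a non-empty finite set $S\subset K^d$ such that every subset of $S$ with at least $\delta|S|$ elements contains a $\bG(K)$-copy of $F$.
\item If $F\subset\Z^d$, there is an integer $D=D(F,\delta)\geq1$ such that every subset of $\Z^d$ of upper Banach density greater than $\delta$ contains a set $t+MF$, where $M$ is an integer matrix of determinant exactly $D$.
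\end{enumerate}
\end{Thm}

Theorems~\ref{thm:colour}, \ref{thm:generic} and \ref{thm:density} are proved in \S\ref{sec:colourings}. The substance of the positive results is the following recurrence theorem, to which \S\ref{sec:nil} and \S\ref{sec:recurrence} are devoted.

\begin{Thm}\label{thm:recurrence}
Let $K$ be a number field and let $(T^v)_{v\in K^d}$ be a measure preserving action of the discrete group $K^d$ on a standard probability space $(X,\mu)$. For every measurable set $E\subset X$ with $\mu(E)>0$ and every finite set $F\subset K^d$, there exists $g\in\bG(K)$ such that
\[ \mu\Big(\bigcap_{p\in F}T^{-gp}E\Big)>0. \]
\end{Thm}

The group $\bG(K)$ is not amenable, so it has no invariant mean with which to average. Nor can it be replaced by its triangular subgroup.

\begin{example}[cf.\ \cite{Kov23}]\label{exa:borel}
Put $Q(x,y)=xy$, divide $\R/2\Z$ into four half-open arcs of length $1/2$, and colour $z\in\R^2$ by the arc containing $Q(z)$. We have
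\[ Q(t)-Q(t+u)-Q(t+v)+Q(t+u+v)=u_1v_2+u_2v_1. \]
If the four points have one colour, the left side is at distance less than $1$ from $2\Z$. If $u_2=0$, the right side is $\det(u,v)$. Thus no parallelogram of area one with a horizontal side is monochromatic.
\end{example}

Bader and Vigdorovich \cite{BV22} face a similar lack of amenability when they look for conjugation invariant points in convex sets of positive-definite functions on an arithmetic group. Their key observation is that a semisimple lattice acts rigidly on the characters of a nilpotent group, and that this can be proved by an induction along the centre whose only deep dynamical input concerns automorphisms of tori \cite[Theorem~4.1 and Proposition~4.2]{BV22}.

Our argument has a similar shape. The nilpotent group corresponds to a Host--Kra factor, and its characters to the morphisms from $K^d$ into that factor. The torus corresponds to the group of polynomial maps from $K^d$ into the last structure group of the factor, and stationary measures correspond to orbit closures. The abelian step rests on one fact: the representation of $\bG(K)$ on a symmetric power of the $\Q$-vector space $K^d$ has no trivial subquotient. Example~\ref{exa:borel} reflects the failure of this fact for the triangular group, and Theorem~\ref{thm:generic} its failure over transcendental fields.

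\subsection{Related works}

The closest results are those of \cite{Gra80} and \cite{Kov23}. Besides treating rectangles, the latter paper constructs colourings which avoid the parallelograms of area one having a side in a given finite set of directions. As far as we know, Theorem~\ref{thm:colour} is new already for $F=\{0,1\}^2$.

Rigidity of linear actions on tori, which goes back to \cite{Fur98}, was applied to patterns in dense subsets of $\Z^d$ by Bj\"orklund and Bulinski \cite{BB17}. There the points of the pattern are moved by different group elements. Bj\"orklund and Fish \cite{BF24} showed that the volumes of the simplices in a dense subset of $\Z^d$ include an infinite arithmetic progression.

Ziegler \cite{Zie06} used nilfactors to find, up to an arbitrarily small error, congruent copies of all large dilates of a finite set inside a dense subset of $\R^d$. Recently, Fr\k{a}czyk and Machado \cite{FM26} used Host--Kra theory to study random subsets of $\Z^d$ whose law is invariant under $\SL_d(\Z)\ltimes\Z^d$. In our problem no such invariant law is given.

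We rely on two deep results: the structure theorem of Candela and Szegedy \cite{CS23}, which extends \cite{HK05} to all countable abelian groups, and the concatenation theorem of Tao and Ziegler \cite{TZ16}. The way we lift recurrence through a compact extension is modelled on \cite{Fur77}. The passage from a linear identity to a colouring is classical \cite{EGMRSS}, and we claim no novelty for the use of derivations of $\R$ as a source of such identities. Our proof gives no bounds in Theorem~\ref{thm:density}, and we do not determine exactly which transcendental configurations are Ramsey.

\subsection{The structure of this paper}

The background on uniformity seminorms and nilspaces is collected in \S\ref{sec:factors}. In \S\ref{sec:nil} we prove Theorem~\ref{thm:nil}, a uniform recurrence statement for nilspaces, beginning with the abelian case. Theorem~\ref{thm:recurrence} is derived from it in \S\ref{sec:recurrence}. The combinatorial statements are treated in \S\ref{sec:colourings}.

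\section{Characteristic factors}\label{sec:factors}

Until the end of \S\ref{sec:recurrence} we fix a number field $K$ and write $V=K^d$ and $G=\bG(K)$. A \emph{$V$-system} is a measure preserving action $T$ of $V$ on a standard probability space $(X,\mu)$. Functions on $X$ are real valued, and $T^vf=f\circ T^v$. The symbol $\avg_{t\in\Phi}$ denotes the average over a finite set $\Phi$.

We recall van der Corput's inequality. Let $(x_t)$ be a bounded family in a Hilbert space, indexed by a countable abelian group with a F{\o}lner sequence $(\Phi_n)$. Then for every non-empty finite subset $R$ of the group,
\begin{equation}\label{eq:vdc}
\limsup_n\Big\|\avg_{t\in\Phi_n}x_t\Big\|^2\leq\avg_{r,r'\in R}\limsup_n\Big|\avg_{t\in\Phi_n}\langle x_{t+r},x_{t+r'}\rangle\Big|.
\end{equation}

\subsection{Uniformity seminorms}

References for this subsection are \cite{HK05} and, for general countable abelian groups, \cite{TZ16}. Let $X$ be a $V$-system and $L\leq V$ a subgroup. For $f\in L^\infty(X)$, let $\|f\|_{L,1}$ be the $L^2$-norm of the projection of $f$ to the $L$-invariant functions, and let
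\begin{equation}\label{eq:seminorm}
\|f\|_{L,k+1}^{2^{k+1}}=\lim_n\avg_{v\in\Phi_n}\|f\cdot T^vf\|_{L,k}^{2^k}.
\end{equation}
The limit exists for every F{\o}lner sequence $(\Phi_n)$ of $L$ and does not depend on it. These are $V$-invariant seminorms. There is a $V$-invariant sub-$\sigma$-algebra $\cZ_L^k$ characterized by
\[ \|f\|_{L,k}=0\iff \mathbb{E}(f\mid\cZ_L^k)=0. \]
In this notation $\cZ_V^{s+1}$ is the \emph{Host--Kra factor of order $s$}.

The construction is compatible with factors: if $f$ is measurable with respect to a $V$-invariant sub-$\sigma$-algebra $\mathcal Y$, then so is $\mathbb{E}(f\mid\cZ_L^k)$, because it coincides with the corresponding conditional expectation computed in the factor $\mathcal Y$.

\begin{thm}[Concatenation for characteristic factors, \cite{TZ16}]\label{thm:TZ}
For subgroups $L,L'\leq V$ and $k,k'\geq1$, we have $\cZ_L^k\cap\cZ_{L'}^{k'}\subset\cZ_{L+L'}^{k+k'-1}$ modulo null sets.
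\end{thm}

We need it in the form of a Bessel inequality, a variant of the one in \cite{TZ16}.

\begin{lem}\label{lem:bessel}
Let $L_1,L_2,\ldots$ be $K$-lines in $V$, any $d$ of which span $V$. Let $m\geq1$ and $s=d(m-1)$. If $f\in L^\infty(X)$ satisfies $\mathbb{E}(f\mid\cZ_V^{s+1})=0$, then
\[ \sum_{i}\big\|\mathbb{E}(f\mid\cZ_{L_i}^m)\big\|_2^2\leq(d-1)\|f\|_2^2. \]
\end{lem}

\begin{proof}
Let $\Pi_i$ be the orthogonal projection onto $L^2(\cZ_{L_i}^m)$. By the compatibility with factors, $\Pi_i$ preserves the range of $\Pi_j$, so these projections commute. A product of $d$ of them with distinct indices is thus the projection onto the intersection of their ranges. By $d-1$ applications of Theorem~\ref{thm:TZ}, this intersection lies in $L^2(\cZ_V^{s+1})$. Hence every such product kills $f$.

Decompose $f$ along the joint eigenspaces of $\Pi_1,\ldots,\Pi_n$. On each eigenspace in which $f$ has a non-zero component, at most $d-1$ of the projections act as the identity. Therefore $\sum_{i\leq n}\langle\Pi_if,f\rangle\leq(d-1)\|f\|_2^2$ for every $n$.
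\end{proof}

The next lemma is the usual control of multiple ergodic averages.

\begin{lem}\label{lem:control}
Let $L=Kw$ be a line in $V$, let $c_1,\ldots,c_m\in K$ be distinct, and let $f_1,\ldots,f_m$ be bounded by $1$. For every F{\o}lner sequence $(\Phi_n)$ of $(K,+)$,
\[ \limsup_n\Big|\avg_{t\in\Phi_n}\int\prod_{i=1}^mT^{c_itw}f_i\dd\mu\Big|\leq\min_i\|f_i\|_{L,m}. \]
\end{lem}

\begin{proof}
Adding a constant to all the $c_i$ does not change the integrals, so we may suppose that they are non-zero. Put $x_t=\prod_iT^{c_itw}f_i$. By symmetry it is enough to show that $\limsup_n\|\avg_{t\in\Phi_n}x_t\|_2\leq\|f_1\|_{L,m}$. For $m=1$ this is the mean ergodic theorem.

Let $m>1$ and assume the claim for $m-1$. Writing $f_i'=T^{c_irw}f_i\cdot T^{c_ir'w}f_i$, we have
\[ \langle x_{t+r},x_{t+r'}\rangle=\int f_m'\prod_{i<m}T^{(c_i-c_m)tw}f_i'\dd\mu. \]
By Cauchy--Schwarz and the induction hypothesis, the term of \eqref{eq:vdc} indexed by $(r,r')$ is at most $\|f_1\cdot T^{c_1(r-r')w}f_1\|_{L,m-1}$. Take $R=\Phi_k$ and let $k\to\infty$. The convergence in \eqref{eq:seminorm} is uniform over translates of a F{\o}lner sequence, since it holds along all F{\o}lner sequences. So H\"older's inequality bounds the upper limit of the right side of \eqref{eq:vdc} by $\|f_1\|_{L,m}^2$.
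\end{proof}

\subsection{Nilspaces}\label{subsec:nilspaces}

\begin{thm}[{\cite[Theorem~5.11]{CS23}}]\label{thm:CS}
Let $X$ be an ergodic $V$-system and let $s\geq1$. The Host--Kra factor of order $s$ of $X$ is isomorphic to a compact $s$-step nilspace $N$, with its Haar measure, on which $V$ acts by continuous translations.
\end{thm}

Only the following basic properties of such a system will be used; see \cite{ACS10,Can17}. There is a tower of compact metric spaces
\[ N=N_s\to N_{s-1}\to\cdots\to N_0=\{\mathrm{pt}\}. \]
Each $N_j$ carries an action $T$ of $V$ by homeomorphisms, an invariant probability measure $\mu_j$, and for every $n$ a closed subset of $N_j^{\{0,1\}^n}$ whose elements are called \emph{cubes}. The measure $\mu_s$ is the Haar measure of $N$. For $1\leq j\leq s$ the following hold.
\begin{enumerate}
\item[(N1)] A compact metrizable abelian group $A_j$ acts freely and continuously on $N_j$, by $(x,a)\mapsto x+a$. This action commutes with $T$ and preserves $\mu_j$. The map $\pi:N_j\to N_{j-1}$ is the quotient by $A_j$; it is $V$-equivariant and $\pi_*\mu_j=\mu_{j-1}$.
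\item[(N2)] For $x\in N_j$ and $v_0,\ldots,v_n\in V$, the family $(T^{v_0+\omega_1v_1+\cdots+\omega_nv_n}x)_{\omega\in\{0,1\}^n}$ is a cube.
\item[(N3)] If $x\in N_j$, $a_\omega\in A_j$, and $(x+a_\omega)_{\omega\in\{0,1\}^{j+1}}$ is a cube, then $\sum_\omega(-1)^{|\omega|}a_\omega=0$.
\end{enumerate}

\begin{defn}
A map $\varphi:V\to N_j$ is a \emph{morphism} if $(\varphi(v_0+\omega_1v_1+\cdots+\omega_nv_n))_\omega$ is a cube for all $n$ and all $v_0,\ldots,v_n\in V$. A map $P$ from $V$ to an abelian group is a \emph{polynomial of degree at most $j$} if all its $(j+1)$-fold differences vanish.
\end{defn}

The set $\Hom(V,N_j)$ of morphisms is compact and metrizable in the topology of pointwise convergence, and $G$ acts on it by precomposition. By (N2), it contains the map $v\mapsto T^{gv}x$ for all $g\in G$ and $x\in N_j$.

\section{Recurrence on nilspaces}\label{sec:nil}

We keep the notation of \S\ref{subsec:nilspaces}. On a nilspace, recurrence holds in a strong form: the recurrent elements of $G$ are syndetic.

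\begin{thm}\label{thm:nil}
Let $0\leq j\leq s$, let $B\subset N_j$ be a Borel set of positive measure, and let $F\subset V$ be a non-empty finite set. There exist a finite set $H\subset G$ and $c>0$ such that
\[ \sum_{h\in H}\mu_j\Big(\bigcap_{p\in F}T^{-ghp}B\Big)\geq c\qquad\text{for every }g\in G. \]
\end{thm}

\subsection{The abelian case}

The induction is driven by the next proposition. It says that every orbit closure of $G$ in a compact group of polynomial maps contains a fixed point.

\begin{prop}\label{prop:abelian}
Let $A$ be a compact metrizable abelian group and $P:V\to A$ a polynomial with $P(0)=0$. For every finite set $F\subset V$ and every open neighbourhood $O$ of $0$ in $A$, there exists $g\in G$ with $P(gF)\subset O$.
\end{prop}

We prepare two lemmas. Symmetric powers of $V$ are taken over $\Q$. Recall that $G$ is generated by its standard root subgroups, each of which is the image of a polynomial homomorphism $K\to G$.

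\begin{lem}\label{lem:no-trivial}
For $k\geq1$, the $G$-module $\Sym^k(V)$ has no non-zero subquotient on which $G$ acts trivially. The same holds for finite direct sums of such modules.
\end{lem}

\begin{proof}
We have $V\otimes_\Q\C=\bigoplus_\sigma\C^d$, where $\sigma$ runs over the embeddings of $K$ in $\C$ and $g$ acts on the $\sigma$-th summand by $\sigma(g)$. Since $K$ is Zariski dense in $\prod_\sigma\C$, consideration of the root subgroups shows that $G$ is Zariski dense in $\prod_\sigma\bG(\C)$. Now
\[ \Sym^k(V)\otimes_\Q\C=\bigoplus_{\sum k_\sigma=k}\ \bigotimes_\sigma\Sym^{k_\sigma}_{\C}(\C^d). \]
The symmetric powers of $\C^d$ are irreducible under both $\SL_d(\C)$ and $\Sp_d(\C)$. Each summand is therefore an irreducible $G$-module of dimension greater than one, and the Jordan--H\"older theorem applies.
\end{proof}

The second lemma is Weyl's theorem over $\Q$. We write $e(\theta)=\exp(2\pi i\theta)$.

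\begin{lem}\label{lem:weyl}
Let $W$ be a finite dimensional $\Q$-vector space and $q:\Q^n\to W$ a map with polynomial coordinates. Let $\psi:W\to\R/\Z$ be a homomorphism which does not vanish on the $\Q$-span of $\{q(t)-q(0):t\in\Q^n\}$. Then $\avg_{t\in\Phi_l}e(\psi(q(t)))\to0$ for every F{\o}lner sequence $(\Phi_l)$ of $\Q^n$.
\end{lem}

\begin{proof}
The set $\{w\in W:\psi(\Q w)=0\}$ is a subspace. After dividing by it, $\psi$ vanishes on no line and $q$ is non-constant. In this situation we argue by induction on $k=\deg q$.

If $k=1$, then $t\mapsto e(\psi(q(t)-q(0)))$ is a non-trivial character of $\Q^n$, and its mean is zero. If $k>1$, let $q_k$ be the top homogeneous part of $q$ and choose $r$ with $q_k(r)\neq0$. For distinct integers $a,b$, the homogeneous part of degree $k-1$ of
\[ t\mapsto q(t+ar)-q(t+br) \]
takes the value $(a-b)kq_k(r)\neq0$ at $t=r$. So this map has degree exactly $k-1$, and the induction hypothesis applies to it. Inequality \eqref{eq:vdc} with $R=\{r,2r,\ldots,Jr\}$ now bounds the upper limit of the squared modulus of our average by $1/J$, and $J$ is arbitrary.
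\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:abelian}]
Let $P$ have degree at most $j$, where $j\geq1$. Put $W=\bigoplus_{k=1}^j\Sym^k(V)$ and consider the $G$-equivariant map
\[ \iota:V\to W,\qquad \iota(v)=(v,v^2,\ldots,v^j). \]
We first show that for every character $\chi:A\to\R/\Z$ there is a homomorphism $\psi_\chi:W\to\R/\Z$ with $\chi\circ P=\psi_\chi\circ\iota$. The $j$-fold difference of $\chi\circ P$ in the directions $v_1,\ldots,v_j$ is a constant, which is symmetric and additive in each $v_i$. Tensor products of $\Q$-vector spaces over $\Z$ and over $\Q$ agree. So this constant equals $\beta(v_1\cdots v_j)$ for a homomorphism $\beta:\Sym^j(V)\to\R/\Z$. Subtracting $v\mapsto\beta(v^j/j!)$ from $\chi\circ P$ lowers the degree. Repeating this we reach a constant, which is zero because $P(0)=0$.

Let $w=(\iota(p))_{p\in F}\in W^F$ and let $W_0$ be the $\Q$-span of $Gw$. The span of $\{gw-w:g\in G\}$ is a submodule of $W_0$, and $G$ acts trivially on the quotient. By Lemma~\ref{lem:no-trivial}, this span is all of $W_0$. Choose $g_1,\ldots,g_k\in G$ such that the vectors $g_iw-w$ span $W_0$, and write each $g_i$ as a product of elements of root subgroups. Multiplying together all the root subgroups which occur, in order and with repetitions, we obtain a polynomial map $\gamma:\Q^n\to G$ such that $\gamma(0)=1$ and every $g_i$ is in its image. The polynomial map $q(t)=\gamma(t)w$ takes values in $W_0$, and the vectors $q(t)-q(0)$ span $W_0$.

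Let $(\Phi_l)$ be a F{\o}lner sequence of $\Q^n$, and let $\nu_l$ be the distribution of
\[ \big(P(\gamma(t)p)\big)_{p\in F}\in A^F \]
for $t$ uniform in $\Phi_l$. The Fourier coefficient of $\nu_l$ at a character $(\chi_p)_{p\in F}$ is $\avg_{t\in\Phi_l}e(\psi(q(t)))$, where $\psi:W^F\to\R/\Z$ has components $\psi_{\chi_p}$. This coefficient equals $1$ if $\psi$ vanishes on $W_0$. Otherwise it tends to $0$, by Lemma~\ref{lem:weyl}.

Hence $\nu_l$ converges weakly to a probability measure $\nu$ all of whose Fourier coefficients are $0$ or $1$. The characters with coefficient $1$ form a subgroup, and $\nu$ is the Haar measure of its annihilator. In particular $0$ is in the support of $\nu$. Thus $\nu_l(O^F)>0$ for large $l$, and some $g=\gamma(t)$ is as required.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:nil}}

We first show that a morphism which is almost constant modulo $A_j$ on a large set is itself almost constant on some $G$-copy of $F$.

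\begin{lem}\label{lem:central}
Let $1\leq j\leq s$, let $F\subset V$ be a non-empty finite set and let $\eta>0$. There exist finite sets $F'\subset V$ and $H_1\subset G$, and $\eta'>0$, such that for every $\varphi\in\Hom(V,N_j)$,
\[ \diam\pi(\varphi(F'))\leq\eta'\quad\Longrightarrow\quad\diam\varphi(hF)\leq\eta\ \text{ for some }h\in H_1. \]
\end{lem}

\begin{proof}
Exhaust $V$ and $G$ by increasing sequences of finite sets $F_n'$ and $H_n'$. If the lemma fails, there are morphisms $\varphi_n$ such that $\diam\pi(\varphi_n(F_n'))\leq1/n$ and $\diam\varphi_n(hF)>\eta$ for all $h\in H_n'$. Let $\varphi\in\Hom(V,N_j)$ be a limit point. Then $\pi\circ\varphi$ is constant, and $\diam\varphi(hF)\geq\eta$ for every $h\in G$.

By (N1) we can write $\varphi(v)=\varphi(0)+P(v)$ with $P:V\to A_j$ and $P(0)=0$. By (N3), $P$ is a polynomial of degree at most $j$. The map $a\mapsto\varphi(0)+a$ is continuous, so Proposition~\ref{prop:abelian} gives $h\in G$ with $\diam\varphi(hF)<\eta$. This is a contradiction.
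\end{proof}

We prove Theorem~\ref{thm:nil} by induction on $j$, for all $B$ and $F$ simultaneously. The case $j=0$ is trivial. Let $j\geq1$, and put $A=A_j$, $\beta=\mu_j(B)$, $m=|F|$ and $\varepsilon=\beta/(12m)$. Integrals over $A$ are taken against its Haar probability measure.

\paragraph*{Step a: good fibres.}
Choose a continuous function $u$ on $N_j$ with $\|u-1_B\|_1<\varepsilon\beta/2$. Let $Y\subset N_{j-1}$ be the set of points $\pi(x)$ such that
\[ \int_A1_B(x+a)\dd a\geq\frac\beta2\qquad\text{and}\qquad\int_A|u-1_B|(x+a)\dd a\leq\varepsilon. \]
The first condition holds on a set of measure at least $\beta/2$. By Markov's inequality, the second fails on a set of measure less than $\beta/2$. So $\mu_{j-1}(Y)>0$.

By compactness there is $\eta>0$ such that $|u(x+a)-u(x'+a)|\leq\varepsilon$ for all $a\in A$, whenever $x,x'$ are at distance at most $\eta$. If such points $x,x'$ both lie over $Y$, then
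\[ \int_A|1_B(x+a)-1_B(x'+a)|\dd a\leq3\varepsilon. \]
Consequently, any $x_1,\ldots,x_m\in\pi^{-1}(Y)$ at mutual distances at most $\eta$ satisfy
\begin{equation}\label{eq:fibre}
\int_A\prod_{i=1}^m1_B(x_i+a)\dd a\geq\frac\beta2-3m\varepsilon=\frac\beta4.
\end{equation}

\paragraph*{Step b: passage to the quotient.}
Let $F'$, $H_1$ and $\eta'$ be given by Lemma~\ref{lem:central} for $F$ and $\eta$. Enlarging $F'$, we may assume that it contains $H_1F$. Choose a Borel set $B'\subset Y$ of positive measure and of diameter at most $\eta'$.

Let $g\in G$, and let $x\in N_j$ satisfy $T^{gv}\pi(x)\in B'$ for all $v\in F'$. Apply the lemma to the morphism $v\mapsto T^{gv}x$. It gives $h\in H_1$ such that the points $T^{ghp}x$, $p\in F$, are at mutual distances at most $\eta$. These points lie over $Y$. As $T$ commutes with $A$, inequality \eqref{eq:fibre} yields
\[ \sum_{h\in H_1}\int_A\prod_{p\in F}1_B\big(T^{ghp}(x+a)\big)\dd a\geq\frac\beta4. \]
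Integrating over $x$, and using that $\mu_j$ is $A$-invariant, we get
\begin{equation}\label{eq:step}
\sum_{h\in H_1}\mu_j\Big(\bigcap_{p\in F}T^{-ghp}B\Big)\geq\frac\beta4\,\mu_{j-1}\Big(\bigcap_{v\in F'}T^{-gv}B'\Big)\qquad(g\in G).
\end{equation}
The induction hypothesis for $B'$ and $F'$ provides a finite set $H'\subset G$ and a constant $c'>0$. Apply \eqref{eq:step} with $gh'$ in place of $g$, and sum over $h'\in H'$. This proves the theorem with $H=H'H_1$ and $c=\beta c'/(4|H'|)$. \qed

\section{Recurrence in arbitrary systems}\label{sec:recurrence}

The estimate of Theorem~\ref{thm:nil} holds for every $g$. We are therefore free to average it over any unipotent subgroup, and we shall choose one along which the Host--Kra factor is almost characteristic.

Fix a non-zero vector $w\in V$ and a non-zero linear form $\ell$ with $\ell(w)=0$, such that the transvections
\[ u_t(v)=v+t\ell(v)w\qquad(t\in K) \]
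belong to $G$. For $\SL_d$ any such pair will do. For $\Sp_d$, let $\ell$ be the symplectic pairing with $w$. In both cases $G$ is transitive on the non-zero vectors, and also on the non-zero linear forms.

\begin{proof}[Proof of Theorem~\ref{thm:recurrence}]
Since $G$ is countable, ergodic decomposition allows us to assume that $X$ is ergodic. We may also assume that $m=|F|\geq2$. Put $s=d(m-1)$ and $f=\mathbb{E}(1_E\mid\cZ_V^{s+1})$. For a bounded function $\phi$ and $g\in G$, write
\[ I(\phi;g)=\int\prod_{p\in F}T^{gp}\phi\dd\mu. \]
By Theorem~\ref{thm:CS}, we may regard $f$ as a non-negative function on a nilspace $N_s$. The set $B=\{f\geq\mu(E)/2\}$ has positive measure, and $f\geq\frac12\mu(E)1_B$. Theorem~\ref{thm:nil} thus gives a finite set $H\subset G$ and $c>0$ with
\begin{equation}\label{eq:syndetic}
\sum_{h\in H}I(f;gh)\geq c\qquad(g\in G).
\end{equation}
As $K$ is infinite, some non-zero linear form is injective on $HF$, and we can write it as $\ell\circ h_0$ with $h_0\in G$. Replacing $H$ by $h_0H$ preserves \eqref{eq:syndetic}. So we assume from now on that $\ell$ is injective on $HF$.

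For each integer $i\geq1$, choose $g_i\in G$ with $g_iw=(1,i,\ldots,i^{d-1})$, and let $L_i=Kg_iw$. Any $d$ of these lines span $V$. Put
\[ f'=1_E-f,\qquad f_i'=\mathbb{E}(f'\mid\cZ_{L_i}^m). \]
By Lemma~\ref{lem:bessel}, $\|f_i'\|_2\to0$. Fix $i$ such that $m|H|\,\|f_i'\|_2<c$.

For $h\in H$ and $p\in F$ we have
\[ g_iu_thp=g_ihp+t\,\ell(hp)\,g_iw, \]
and for a given $h$ the coefficients $\ell(hp)$ are distinct. By telescoping, $I(1_E;g_iu_th)-I(f;g_iu_th)$ is a sum of $m$ integrals. Each has the form
\[ \int\prod_{p\in F}T^{t\ell(hp)g_iw}\phi_p\dd\mu, \]
where the functions $\phi_p$ are bounded by $1$ and independent of $t$, and one of them is a translate of $f'$. In that factor write $f'=f_i'+(f'-f_i')$. The first summand contributes at most $\|f_i'\|_2$ in absolute value. The second is bounded and has $\|f'-f_i'\|_{L_i,m}=0$. By Lemma~\ref{lem:control}, its contribution tends to zero on average over a F{\o}lner sequence $(\Phi_n)$ of $K$. Together with \eqref{eq:syndetic}, this gives
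\[ \liminf_n\avg_{t\in\Phi_n}\sum_{h\in H}I(1_E;g_iu_th)\geq c-m|H|\,\|f_i'\|_2>0. \]
Hence $I(1_E;g)>0$ for some $g=g_iu_th$.
\end{proof}

\section{Colourings and dense sets}\label{sec:colourings}

\subsection{Algebraic configurations}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Let $V=K^d$ and let $(\Phi_n)$ be a F{\o}lner sequence of $V$. If item~1 fails, there are sets $E_n\subset\Phi_n$ with $|E_n|\geq\delta|\Phi_n|$ which contain no $\bG(K)$-copy of $F$. Let $X=\{0,1\}^V$ be the space of subsets of $V$, with the action $T^vx=x-v$, and let $E=\{x\in X:0\in x\}$. Any weak limit point $\mu$ of the measures $\avg_{v\in\Phi_n}\delta_{E_n-v}$ is invariant and satisfies $\mu(E)\geq\delta$. For every $g\in\bG(K)$, the set
\[ \bigcap_{p\in F}T^{-gp}E=\{x\in X:gF\subset x\} \]
is clopen, and it is null for each of these measures. It is therefore $\mu$-null, contrary to Theorem~\ref{thm:recurrence}.

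For item~2, take $S$ as in item~1 with $K=\Q$. For each of the finitely many $\bG(\Q)$-copies of $F$ inside $S$, fix an expression $t+gF$. Let $q\geq1$ be a common denominator for the points of $S$ and the entries of these matrices $g$. If $E\subset\Z^d$ has upper Banach density greater than $\delta$, then by averaging some translate of $qS$ meets $E$ in at least $\delta|S|$ points. So $E$ contains a translate of $qgF$ for one of the chosen $g$. The matrix $qg$ is integral and has determinant $D=q^d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:colour}]
The abstract group $\R^d$ is abelian, so it carries a translation invariant mean defined on all bounded functions. Choose a colour class $E$ of mass $\delta>0$. Given $K$, $F$ and $M$, let $S$ be as in Theorem~\ref{thm:density}. The function
\[ z\mapsto\big|\{v\in S:z+Mv\in E\}\big| \]
has mean $\delta|S|$ and takes finitely many values. So it is at least $\delta|S|$ at some point $z$. The corresponding subset of $S$ contains a set $t+gF$ with $g\in\bG(K)$, and then $z+Mt+MgF\subset E$.
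\end{proof}

The same proof applies to any Lebesgue measurable set $E$ of positive upper density, by averaging over large balls in place of the mean.

\subsection{Transcendental configurations}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Write $F=\{p_1,\ldots,p_7\}$. The real polynomials of degree at most two on the plane form a space of dimension six. Hence there are real numbers $c_1,\ldots,c_7$, not all zero, such that
\begin{equation}\label{eq:quadratic}
\sum_{i=1}^7c_iQ(p_i)=0\qquad\text{whenever }\deg Q\leq2.
\end{equation}
In particular $\sum_ic_i=0$, so after renumbering $c_1$ and $c_2$ are non-zero. Choose $\xi\in\R^2$ with $\det(p_1-p_2,\xi)=1$.

A derivation of the field $\R$ can be prescribed freely on a transcendence basis over $\Q$. So there is a derivation $\partial$ which, applied coordinatewise, satisfies
\[ \partial p_1=\xi/c_1,\qquad\partial p_2=-\xi/c_2,\qquad\partial p_i=0\quad(i\geq3). \]
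Define $\Theta:\R^2\to\R$ by $\Theta(x)=\det(x,\partial x)$. Let $x_i=t+gp_i$, where $t\in\R^2$ and $g\in\GL_2(\R)$. By the Leibniz rule,
\[ \sum_ic_i\Theta(x_i)=\sum_ic_i\det\big(t+gp_i,\ \partial t+(\partial g)p_i\big)+\sum_ic_i\det\big(t+gp_i,\ g\,\partial p_i\big). \]
The first sum vanishes by \eqref{eq:quadratic}. The second equals $\det(g(p_1-p_2),g\xi)=\det g$. Since $\sum_ic_i=0$, we conclude that
\begin{equation}\label{eq:identity}
\sum_{i=1}^7\big(c_i\Theta(x_i)-c_i\Theta(x_1)\big)=\det g.
\end{equation}
Divide $\R/2\Z$ into sixteen half-open arcs of length $1/8$, and colour a point $x$ by the list of arcs containing $c_1\Theta(x),\ldots,c_7\Theta(x)$. If $x_1,\ldots,x_7$ have the same colour, the left side of \eqref{eq:identity} is within $7/8$ of $2\Z$. This is impossible when $\det g=\pm1$.
\end{proof}

\begin{thebibliography}{EGMRSS}

\bibitem[ACS10]{ACS10}
O.~Antol\'in Camarena and B.~Szegedy.
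\newblock Nilspaces, nilmanifolds and their morphisms.
\newblock arXiv:1009.3825, 2010.

\bibitem[BB17]{BB17}
M.~Bj\"orklund and K.~Bulinski.
\newblock Twisted patterns in large subsets of $\Z^N$.
\newblock {\em Comment. Math. Helv.}, 92, 2017.

\bibitem[BF24]{BF24}
M.~Bj\"orklund and A.~Fish.
\newblock Simplices in large sets and directional expansion in ergodic actions.
\newblock {\em Forum Math. Sigma}, 12, 2024.

\bibitem[BV22]{BV22}
U.~Bader and I.~Vigdorovich.
\newblock Charmenability and stiffness of arithmetic groups.
\newblock arXiv:2208.07347, 2022.

\bibitem[Can17]{Can17}
P.~Candela.
\newblock Notes on nilspaces: algebraic aspects; Notes on compact nilspaces.
\newblock {\em Discrete Anal.}, Papers No.~15 and~16, 2017.

\bibitem[CS23]{CS23}
P.~Candela and B.~Szegedy.
\newblock Nilspace factors for general uniformity seminorms, cubic exchangeability and limits.
\newblock {\em Mem. Amer. Math. Soc.}, 287(1425), 2023.

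\bibitem[EG79]{EG79}
P.~Erd\H{o}s and R.~L. Graham.
\newblock Old and new problems and results in combinatorial number theory: van der Waerden's theorem and related topics.
\newblock {\em Enseign. Math. (2)}, 25:325--344, 1979.

\bibitem[EGMRSS]{EGMRSS}
P.~Erd\H{o}s, R.~L. Graham, P.~Montgomery, B.~L. Rothschild, J.~Spencer and E.~G. Straus.
\newblock Euclidean Ramsey theorems.~I.
\newblock {\em J. Combin. Theory Ser. A}, 14:341--363, 1973.

\bibitem[FM26]{FM26}
M.~Fr\k{a}czyk and S.~Machado.
\newblock $\mathrm{ASL}_n(\Z)$ invariant random subsets of $\Z^n$.
\newblock arXiv:2605.16921, 2026.

\bibitem[Fur77]{Fur77}
H.~Furstenberg.
\newblock Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions.
\newblock {\em J. Analyse Math.}, 31:204--256, 1977.

\bibitem[Fur98]{Fur98}
H.~Furstenberg.
\newblock Stiffness of group actions.
\newblock In {\em Lie groups and ergodic theory (Mumbai, 1996)}, pages 105--117, 1998.

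\bibitem[Gra80]{Gra80}
R.~L. Graham.
\newblock On partitions of $\mathbb{E}^n$.
\newblock {\em J. Combin. Theory Ser. A}, 28:89--97, 1980.

\bibitem[HK05]{HK05}
B.~Host and B.~Kra.
\newblock Nonconventional ergodic averages and nilmanifolds.
\newblock {\em Ann. of Math. (2)}, 161:397--488, 2005.

\bibitem[Kov23]{Kov23}
V.~Kova\v{c}.
\newblock Coloring and density theorems for configurations of a given volume.
\newblock arXiv:2309.09973, 2023.

\bibitem[TZ16]{TZ16}
T.~Tao and T.~Ziegler.
\newblock Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors.
\newblock {\em Discrete Anal.}, Paper No.~13, 2016.

\bibitem[Zie06]{Zie06}
T.~Ziegler.
\newblock Nilfactors of $\R^m$-actions and configurations in sets of positive upper density in $\R^m$.
\newblock {\em J. Anal. Math.}, 99:249--266, 2006.

\end{thebibliography}

\end{document}
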